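\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\title{The $\ell^p$-$C^*$-algebras of free groups are pairwise nonisomorphic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Hi}{\mathcal H}
\newcommand{\mc}{\mathcal}
\newcommand{\sT}{\mathsf T}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\lla}{\langle}
\newcommand{\rra}{\rangle}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a discrete group and $2\leq p\leq\infty$. Brown and Guentner used the representations of $\Gamma$ with $\ell^p$ coefficients to define a $C^*$-algebra $C^*_{\ell^p}(\Gamma)$. For the free groups $\F_d$, Okayasu proved that the canonical maps between these algebras are not injective. This leaves open whether the algebras themselves depend on $p$. We prove that there is a unital $*$-homomorphism $C^*_{\ell^q}(\F_d)\to C^*_{\ell^p}(\F_d)$ if and only if $q\geq p$, and that the algebras $C^*_{\ell^p}(\F_d)$ are pairwise not even Morita equivalent. The same is true of every almost treeable group which contains $\F_2$, and in particular of all lattices in $SL(2,\R)$ and $SL(2,\C)$. As a further application, we show for these groups that when $p>2$ every exact subalgebra of $C^*_{\ell^p}(\Gamma)$ generates an injective von Neumann algebra in the regular representation.
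\end{abstract}

\maketitle

\section{Introduction}

A basic question about any algebra built from a group is how much of the construction can be read off from the result. For the Fourier and Fourier-Stieltjes algebras the answer is complete, since Martin Walter showed that they determine the group \cite{walt}. For operator algebras such questions tend to be much harder. That the reduced $C^*$-algebras of the free groups $\F_d$ depend on $d$ was only established when Mihai Pimsner and Dan Voiculescu computed their $K$-theory \cite{pv}.

Nate Brown and Erik Guentner added a continuous parameter to this picture \cite{bg}. For $2\leq p\leq\infty$ they completed the group ring of a discrete group $\Gamma$ with respect to the representations having a dense set of $\ell^p$ coefficients. The resulting algebras $C^*_{\ell^p}(\Gamma)$ run from $C^*_r(\Gamma)$ at $p=2$ to $C^*(\Gamma)$ at $p=\infty$. Rui Okayasu proved that for $\Gamma=\F_d$ these completions are all distinct \cite{o}, a result also obtained by Higson and by Ozawa. Matthew Wiersma extended it to all groups containing $\F_2$ \cite{w}, and to $SL(2,\R)$ in his study of the dual spaces $B_{L^p}(G)$ \cite{wf}. Many further groups were treated by Ebrahim Samei and Wiersma \cite{sw} and by Tim de Laat and Timo Siebenand \cite{dls}.

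In all of these results the word ``distinct'' means that the \emph{canonical} quotient map is not injective. They do not say whether the $C^*$-algebras are isomorphic. The usual invariants give no help with this. For $2<p<\infty$, each $C^*_{\ell^p}(\F_d)$ has a unique trace. Alcides Buss, Siegfried Echterhoff and Rufus Willett showed that they all have the same $K$-theory \cite{bew}. Zhong-Jin Ruan and Wiersma showed that none of them is exact or has the local lifting property \cite{rw} (see also \cite{prs}). As far as we know, no two of these algebras, for a fixed $d$, have previously been shown to be nonisomorphic.

In this paper we show that $p$ is an invariant of the $C^*$-algebra. For $p,q\in[2,\infty]$ and $2\leq d,d'\leq\infty$, we prove that
$$\text{there is a unital $*$-homomorphism } C^*_{\ell^q}(\F_{d'})\to C^*_{\ell^p}(\F_{d})\quad\Longleftrightarrow\quad q\geq p,$$
and that these two algebras are Morita equivalent only when $p=q$ and $d=d'$ (Corollary \ref{free}). The main result, Theorem \ref{main}, allows any almost treeable group in place of $\F_d$. Thus the exponent $p$ is also recovered from $C^*_{\ell^p}(\Gamma)$ when $\Gamma$ is a lattice in $SL(2,\R)$ or $SL(2,\C)$. The same method shows that, for $p>2$, the failure of exactness is inherited by every subalgebra of $C^*_{\ell^p}(\Gamma)$ whose image generates a noninjective subalgebra of $VN(\Gamma)$ (Theorem \ref{exact}).

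The proof compares two growth rates. In $C^*_{\ell^q}(\F_2)$, a sum of $m$ short words with unitary matrix coefficients has norm at most about $m^{1-1/q}$. We show that, under any unital homomorphism into $C^*_{\ell^p}(\Gamma)$, some such sum acquires norm at least about $m^{1-1/p}$. There are two difficulties. The images of the words have arbitrary Fourier series, and they are not determined by these series because $C^*_{\ell^p}(\Gamma)\to C^*_r(\Gamma)$ has a kernel. We deal with both by constructing $\ell^p$-representations which are adapted to given elements of $VN(\Gamma)$ and which, in the limit, do not see the kernel.

Several older ideas enter the argument. Positive definite functions obtained by multiplying contractions along a tree are due to Marek Bo\.zejko \cite{boz}, and the use of finite quotients of free groups to test tensor norms goes back to Simon Wassermann \cite{was}. Section \ref{walk} plays the multipliers of Uffe Haagerup \cite{h79} against a spectral gap, in the spirit of Sorin Popa's arguments for free group factors \cite{po}.

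The paper proceeds in the following order. Sections \ref{prelim} and \ref{forests} collect background on $\ell^p$-representations and on random forests. Section \ref{construction} constructs the representations, and section \ref{walk} finds elements on which they are large. The isomorphism problem is settled in section \ref{homs}, and exact subalgebras are treated in section \ref{subalgebras}.

\section{Preliminaries on $\ell^p$-representations and their $C^*$-algebras}\label{prelim}

Groups are countable and discrete, and tensor products of $C^*$-algebras are minimal. Inner products are linear in the first variable. We write $\Tr$ and $\tr$ for the usual and the normalized trace on matrices, and $\mc K$ for the compact operators on $\ell^2$.

A unitary representation $\pi$ of $\Gamma$ is an \emph{$\ell^p$-representation} if $g\mapsto\lla\pi(g)\xi,\eta\rra$ lies in $\ell^p(\Gamma)$ for all $\xi,\eta$ in a dense subspace. The algebra $C^*_{\ell^p}(\Gamma)$ is the completion of $\C[\Gamma]$ in the supremum of the norms coming from these representations. For $q\geq p$ there is a canonical quotient map $C^*_{\ell^q}(\Gamma)\to C^*_{\ell^p}(\Gamma)$. The quotient map onto $C^*_{\ell^2}(\Gamma)=C^*_r(\Gamma)$, as well as its matrix amplifications, will be denoted by $\lambda$. We use two standard facts.
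\begin{itemize}
\item If $H$ is a subgroup of $\Gamma$, then $C^*_{\ell^p}(H)$ embeds canonically in $C^*_{\ell^p}(\Gamma)$ \cite{w}.
\item A positive definite function $\Phi\colon\Gamma\to M_d$ with $\Phi(e)=1$ and entries in $\ell^p(\Gamma)$ extends to a unital completely positive map on $C^*_{\ell^p}(\Gamma)$. Indeed, its minimal dilation is an $\ell^p$-representation.
\end{itemize}

Let $\tau$ be the canonical trace on the group von Neumann algebra $VN(\Gamma)$. We regard group elements as unitaries in $VN(\Gamma)$. For $x\in VN(\Gamma)$ we put $\widehat x=x\delta_e\in\ell^2(\Gamma)$, so that $\widehat x(g)=\tau(xg^{-1})$ and $\|x\|_2=\|\widehat x\|_2$.

The upper estimate we need is a matrix version of one in \cite{o}, and the proof is the same as in \cite{o,sw}.

\begin{lemma}\label{upper}
Let $2\leq q<\infty$, let $W\subset\F_2$ be a set of $m$ words of length at most $n$, and let $V_g\in M_d$ be contractions. Then
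$$\Big\|\sum_{g\in W}g\otimes V_g\Big\|_{C^*_{\ell^q}(\F_2)\otimes M_d}\leq (n+1)^2\,m^{1-1/q}.$$
\end{lemma}

\begin{proof}
Let $u$ and $\check u$ be the indicator functions of $W$ and $W^{-1}$. Convolution by either has norm $m$ on $\ell^1$, and norm at most $(n+1)^2m^{1/2}$ on $\ell^2$ by Haagerup's inequality \cite{h79}. By interpolation, it has norm at most $C=(n+1)^2m^{1-1/q}$ on $\ell^{q'}$, where $q'$ is conjugate to $q$.

Let $\pi$ be an $\ell^q$-representation and $X=\sum\pi(g)\otimes V_g$. Then $(X^*X)^N=\sum_g\pi(g)\otimes Z_N(g)$ with $\|Z_N(g)\|\leq(\check u*u)^{*N}(g)$. By H\"older's inequality, $\lla(X^*X)^N\zeta,\zeta\rra\leq C_\zeta\, C^{2N}$ for all $N$ and a dense set of vectors $\zeta$. The spectral theorem now gives $\|X\|\leq C$.
\end{proof}

\begin{corollary}\label{trace}
For $2\leq q<\infty$, the only tracial state on $C^*_{\ell^q}(\F_2)$ is $\tau\circ\lambda$.
\end{corollary}

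\begin{proof}
Let $g\neq e$. Its centralizer is cyclic and has at most $4n+1$ elements of length at most $2n$. So $W=\{hgh^{-1}:|h|\leq n\}$ has at least $3^n/(4n+1)$ elements. A tracial state $\varphi$ is constant on $W$, and Lemma \ref{upper} gives $|\varphi(g)|\leq(2n+|g|+1)^2|W|^{-1/q}\to0$.
\end{proof}

\section{Preliminaries on invariant random forests}\label{forests}

A \emph{forest} on $\Gamma$ is a graph without cycles whose vertex set is $\Gamma$. An \emph{invariant random forest} is a random forest $\sT$ whose law is invariant under left translation. We write $d(g,g')$ for the distance in $\sT$. It is infinite when $g$ and $g'$ lie in different components, and we set $r^\infty=0$ for $0<r<1$. Expectation over $\sT$ is denoted by $\E$. A reader interested only in finitely generated free groups may take $\sT$ to be the Cayley tree throughout.

Following Lewis Bowen \cite{bow}, we call $\Gamma$ \emph{almost treeable} if for every finite $E\subset\Gamma$ and $\varepsilon>0$ there is an invariant random forest in which each $g\in E$ is connected to $e$ with probability greater than $1-\varepsilon$. Free groups have this property. More examples come from the next proposition, which is known (see \cite{bow}); we include the short proof.

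\begin{prop}\label{extension}
If $N$ is an almost treeable normal subgroup of $\Gamma$ and $A=\Gamma/N$ is amenable, then $\Gamma$ is almost treeable.
\end{prop}

\begin{proof}
Write $\bar g$ for the image of $g$ in $A$, and fix a section $\varsigma\colon A\to\Gamma$ with $\varsigma(1)=e$. Given $E$ and $\varepsilon$, choose a finite $K\subset A$ with $|K\cap\bar gK|>(1-\varepsilon)|K\cup\bar gK|$ for $g\in E$. Give the points of $A$ independent uniform labels in $[0,1]$. Declare $\alpha\sim\alpha'$ if the least labels in $\alpha K$ and in $\alpha'K$ occur at the same point. The class of $\alpha$ lies in $\alpha KK^{-1}$, and $1\sim\bar g$ with probability greater than $1-\varepsilon$ for $g\in E$. Call the member of a class with the least label its leader.

On each coset of $N$ which is a leader, place an independent translate of an invariant random forest $\sT_0$ on $N$. Join every other vertex $v$ to $v\varsigma(\bar v^{-1}\alpha)$, where $\alpha$ is the leader of the class of $\bar v$. This only adds leaves, so we obtain an invariant random forest on $\Gamma$. Suppose $1\sim\bar g$ with leader $\alpha$. Then $e$ and $g$ are equal or adjacent to $\varsigma(\alpha)$ and $g\varsigma(\bar g^{-1}\alpha)$, respectively. The quotient of these two elements lies in a finite subset of $N$ which depends only on $E$ and $K$. So a suitable $\sT_0$ connects $e$ to $g$ with probability greater than $1-2\varepsilon$.
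\end{proof}

\begin{example}\label{lattices}
Virtually free and free-by-cyclic groups are almost treeable. So are surface groups, since their commutator subgroups are free, and hence so are all lattices in $SL(2,\R)$. By the virtual fibering theorems of Ian Agol \cite{ag} and Daniel Wise \cite{wise}, a lattice in $SL(2,\C)$ has a finite index normal subgroup which is an extension of $\Z$ by a free or surface group. So these lattices are almost treeable too. All of these lattices contain $\F_2$.
\end{example}

We say that $\sT$ has \emph{range in $S$} if $v^{-1}v'\in S$ for every edge $\{v,v'\}$. Starting from any invariant random forest, we may delete the edges which violate this condition for a large finite symmetric set $S$, and then take $r$ close to $1$. Monotone convergence gives the following.

\begin{lemma}\label{range}
Let $\Gamma$ be almost treeable, $E\subset\Gamma$ finite and $\varepsilon>0$. There are a finite set $S$, an invariant random forest with range in $S$, and $0<r<1$ such that $\E\,r^{d(e,g)}>1-\varepsilon$ for all $g\in E$.
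\end{lemma}

\section{Positive definite functions built from a forest}\label{construction}

In this section we construct completely positive maps on $C^*_{\ell^p}(\Gamma)$ which detect prescribed elements of $VN(\Gamma)$. Fix an invariant random forest $\sT$, a number $0<r<1$, an element $s\neq e$ of $\Gamma$, and a Borel function $\chi$ from forests to the closed unit disc.

Let $\mathbf 1(g,g';v,v')$ be $1$ if $\{v,v'\}$ is an edge of $\sT$ and there is a simple path from $g$ to $g'$ which crosses it from $v$ to $v'$. Let it be $0$ otherwise. Put
$$\kappa(g,g')=\E\big[\chi(\sT)\,r^{d(g,g')-1}\,\mathbf 1(g,g';e,s)\big],$$
and for $z,x,x'\in VN(\Gamma)$ define
$$\mc B(z;x,x')=\sum_{g,g'\in\Gamma}\kappa(g,g')\,\widehat z(g^{-1}g')\,\widehat x(g)\,\overline{\widehat{x'}(g')}.$$
Let $\kappa_0$ be the kernel obtained when $\chi=1$, so that $|\kappa|\leq\kappa_0\leq1$. By invariance,
$$\sum_g\kappa_0(g,gh)=\E\sum_v r^{d(e,h)-1}\mathbf 1(e,h;v,vs)\leq\sup_n nr^{n-1}\leq\frac1{1-r}.$$
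The Cauchy-Schwarz inequality shows that the series defining $\mc B$ converges absolutely, even with $\kappa_0$ in place of $\kappa$, and that
\begin{equation}\label{Bbound}
|\mc B(z;x,x')|\leq(1-r)^{-1/2}\|z\|_2\|x\|_2\|x'\|_2.
\end{equation}

Call a tuple $x_1,\ldots,x_m$ in $VN(\Gamma)$ \emph{admissible} if each $x_j$ is a contraction and $\|\sum c_jx_j\|_2^2\leq\sum|c_j|^2$ for all scalars $c_j$. For each $m$, fix a decreasing sequence of finite index normal subgroups of $\F_m$ with trivial intersection. Let $U_{1,n},\ldots,U_{m,n}\in M_{d_n}$ be the images of the free generators in the regular representation of the $n$th quotient. These are permutation matrices, and every nontrivial reduced word in them has trace $0$ for large $n$.

\begin{prop}\label{maps}
Let $2\leq p<\infty$, and let $x_1,\ldots,x_m$ and $x_1',\ldots,x'_m$ be admissible. There are unital completely positive maps $\Phi_n\colon C^*_{\ell^p}(\Gamma)\to M_{d_n}$ such that
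$$\lim_{n\to\infty}\tr\big(\Phi_n(z)U_{j,n}^*\big)=\frac{1-r}{4}\,(4m)^{-1/p}\,\mc B(\lambda(z);x_j,x_j')$$
for all $z\in C^*_{\ell^p}(\Gamma)$ and $1\leq j\leq m$.
\end{prop}

\begin{proof}
Put $t=(4m)^{-1/p}$. Until the last step we fix $n$ and write $U_j=U_{j,n}$.

\emph{Step 1: the operators.} Let $\mc V$ be the direct sum of one main copy of $\ell^2(\Gamma)$ and $2m$ further copies indexed by the pairs $(j,\pm)$. Let $\Lambda$ act on $\mc V$ by the left regular representation in each copy, and let $\eta_0$ be $\delta_e$ in the main copy. Define $\eta_j^+$ to have component $x_j\delta_e$ in the main copy, component $(1-x_jx_j^*)^{1/2}\delta_e$ in the copy $(j,+)$, and no others. Define $\eta_j^-$ in the same way from $x_j'$ and the copy $(j,-)$. Since $\tau$ is a trace,
\begin{equation}\label{tracial}
\lla\Lambda(g)\eta_j^\pm,\eta_j^\pm\rra=\tau(g).
\end{equation}
In other words, the translates of each $\eta_j^\pm$ are orthonormal. By admissibility, $\|\sum c_j\eta_j^\pm\|^2\leq2\sum|c_j|^2$ for either sign. Therefore the operators
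$$H_v=\frac12\sum_{j=1}^m\lla\,\cdot\,,\Lambda(v)\eta_j^-\rra\,\Lambda(v)\eta_j^+\otimes U_j\qquad(v\in\Gamma)$$
are contractions on $\mc V\otimes\C^{d_n}$. Write $H_v^+=H_v$ and $H_v^-=H_v^*$. Let $J_g\colon\C^{d_n}\to\mc V\otimes\C^{d_n}$ be the isometry $\xi\mapsto\Lambda(g)\eta_0\otimes\xi$.

By \eqref{tracial} and Bessel's inequality, $\sum_v\|H_v^\pm\zeta\|^2\leq m\|\zeta\|^2$ and $\sum_g\|J_g^*\zeta\|^2\leq\|\zeta\|^2$ for every vector $\zeta$. All of these operators are contractions and $p\geq2$, so
\begin{equation}\label{bessel}
\sum_v\|H_v^\pm\zeta\|^p\leq m\|\zeta\|^p,\qquad\sum_g\|J_g^*\zeta\|^p\leq\|\zeta\|^p.
\end{equation}

\emph{Step 2: the positive definite function.} For an oriented edge $(v,v')$ of $\sT$, let $\chi(v,v')=\chi(v^{-1}\sT)$ if $v'=vs$ and $\chi(v,v')=0$ otherwise. Put
$$T(v,v')=r1+\frac{(1-r)t}{2}\Big(\chi(v,v')H_v+\overline{\chi(v',v)}H_{v'}^*\Big).$$
This is a contraction, and $T(v',v)=T(v,v')^*$. If $g=g_0,g_1,\ldots,g_N=g'$ is a simple path in $\sT$, set
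$$K(g,g')=J_g^*\,T(g_0,g_1)\cdots T(g_{N-1},g_N)\,J_{g'}\in M_{d_n}.$$
Set $K(g,g')=0$ if there is no such path.

The kernel $K$ is positive definite, as in \cite{boz}. To see this, choose a root in each component, and choose isometries $W_v$ ($v\in\Gamma$) from $\mc V\otimes\C^{d_n}$ into a larger space with mutually orthogonal ranges. Put $Y_v=W_v$ at the roots and
$$Y_{v'}=Y_vT(v,v')+W_{v'}\big(1-T(v,v')^*T(v,v')\big)^{1/2}$$
when $v'$ is a child of $v$. Induction on the distances to the root gives $K(g,g')=(Y_gJ_g)^*(Y_{g'}J_{g'})$.

The kernel is unchanged when $\sT$, $g$ and $g'$ are all translated by the same element. Hence $\Phi_n(g)=\E K(e,g)$ is a positive definite function on $\Gamma$ with $\Phi_n(e)=1$.

\emph{Step 3: summability.} Expanding the product gives
\begin{equation}\label{expansion}
K(g,g')=\sum_{\mathfrak m}r^{d(g,g')-l}\Big(\frac{1-r}2\Big)^l\,t^l\,c_{\mathfrak m}\;J_g^*H_{v_1}^{\epsilon_1}\cdots H_{v_l}^{\epsilon_l}J_{g'}.
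\end{equation}
Here $\mathfrak m=((v_1,\epsilon_1),\ldots,(v_l,\epsilon_l))$ runs over the sequences, with $l\geq0$, for which $\{v_1,v_1s\},\ldots,\{v_l,v_ls\}$ are distinct edges of the path, listed in order. The $i$th of them is crossed from $v_i$ to $v_is$ if $\epsilon_i=+$ and in the other direction if $\epsilon_i=-$. The scalar $c_{\mathfrak m}$ is a product of values of $\chi$ and their conjugates, so $|c_{\mathfrak m}|\leq1$.

The weights $r^{d(g,g')-l}((1-r)/2)^l$ have sum at most $1$. By convexity, and then by \eqref{bessel} applied from left to right, every unit vector $\xi$ satisfies
$$\sum_g\|K(g,e)\xi\|^p\leq\sum_{l\geq0}t^{pl}\sum_{\epsilon_1,\ldots,\epsilon_l}\ \sum_{v_1,\ldots,v_l}\ \sum_g\big\|J_g^*H_{v_1}^{\epsilon_1}\cdots H_{v_l}^{\epsilon_l}J_e\xi\big\|^p\leq\sum_{l\geq0}(2mt^p)^l=2.$$
Taking expectations shows that the entries of $\Phi_n$ lie in $\ell^p(\Gamma)$. So $\Phi_n$ extends to a unital completely positive map on $C^*_{\ell^p}(\Gamma)$.

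\emph{Step 4: the limit.} The matrix $J_e^*H_{v_1}^{\epsilon_1}\cdots H_{v_l}^{\epsilon_l}J_g$ is a linear combination of the words $U_{j_1}^{\epsilon_1}\cdots U_{j_l}^{\epsilon_l}$, with coefficients independent of $n$. Suppose that $j_{i+1}=j_i$ and $\epsilon_{i+1}=-\epsilon_i$ for some $i$. Then the coefficient contains the factor $\lla\Lambda(v_{i+1})\eta,\Lambda(v_i)\eta\rra$, where $\eta=\eta_{j_i}^{-\epsilon_i}$. The two edges are distinct, so $v_i\neq v_{i+1}$, and this factor is $0$ by \eqref{tracial}. Thus only reduced words occur.

It follows that, for large $n$, only the terms of \eqref{expansion} with $l=1$ and $\epsilon_1=+$ contribute to $\tr(K(e,g)U_{j,n}^*)$. This trace is then equal to
$$\frac{(1-r)t}{4}\sum_v\chi(v^{-1}\sT)\,r^{d(e,g)-1}\,\mathbf 1(e,g;v,vs)\,\widehat{x_j}(v^{-1})\,\overline{\widehat{x_j'}(v^{-1}g)}.$$
By invariance, the expectation of the sum is $\mc B(g;x_j,x_j')$. Dominated convergence gives the stated limit for $z=g$, and hence for $z\in\C[\Gamma]$. The functionals on the left have norm at most $1$, and the one on the right is bounded on $C^*_{\ell^p}(\Gamma)$ by \eqref{Bbound}. So the formula holds for all $z$.
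\end{proof}

\section{Random products of unitaries in $VN(\Gamma)$}\label{walk}

Proposition \ref{maps} is useful only where $\mc B$ is large. We now show that this happens at many products of any given nonamenable set of unitaries. No assumption is made on the decay of their Fourier coefficients.

Throughout this section $\Gamma$ is almost treeable, $\mc M=M_k(VN(\Gamma))$, and $P\in\mc M$ is a nonzero projection. Let $\tau_P=c\,(\Tr\otimes\tau)$, with $c\geq1/k$ chosen so that $\tau_P(P)=1$, and let $\mc L=L^2(\mc M,\tau_P)$. An element $y\in\mc M$ has entries $y_{\alpha\beta}\in VN(\Gamma)$ and Fourier coefficients $\widehat y(g)\in M_k$. We fix $0<\rho<1$ and a finitely supported symmetric probability measure $\mu$ on the unitary group of $P\mc MP$ such that
\begin{equation}\label{gap}
\Big\|\sum_y\mu(y)\,y\otimes\bar y\Big\|_{\mc M\otimes\overline{\mc M}}\leq\rho.
\end{equation}

For an even integer $L$, let $y$ and $y'$ be independent with law $\mu^{*L}$, and write $\E_\mu$ for the corresponding expectation. They are unit vectors in $\mc L$. Since $|\lla y,\zeta\rra|^2=\lla(y\otimes\bar y)(P\otimes\bar P),\zeta\otimes\bar\zeta\rra$, it follows from \eqref{gap} that
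\begin{equation}\label{spread}
\E_\mu|\lla y,\zeta\rra|^2\leq\rho^L\|\zeta\|^2\qquad(\zeta\in\mc L).
\end{equation}

\begin{lemma}\label{edge}
Let $0<\delta<\frac1{20}\log(1/\rho)$. There are an invariant random forest $\sT$ and $0<r<1$ with the following property. For every sufficiently large even $L$ one can choose $s$ and $\chi$ as in section \ref{construction}, and $o\in\Gamma$, so that
$$c\sum_{\alpha,\beta,\gamma=1}^k\E_\mu\,\mc B\big((y^*y')_{\beta\gamma};\,o^{-1}y_{\alpha\beta},\,o^{-1}y'_{\alpha\gamma}\big)\geq e^{-4\delta L}.$$
\end{lemma}

\begin{proof}
Given $\sT$ and $r$, put $\phi(g)=\E\,r^{d(e,g)}$. For a unitary $z$ of $P\mc MP$, put
$$\psi(z)=c\sum_g\phi(g)\Tr\big(\widehat z(g)\widehat z(g)^*\big),$$
and let $a_n=\sum_z\mu^{*n}(z)\psi(z)$. If $\phi$ were replaced by $1$, then $\psi$ would be identically $1$. So Lemma \ref{range} lets us fix $r$ and a forest $\sT$, with range in a finite set $S$, such that $a_1\geq e^{-\delta}$. Enlarging $S$ if necessary, we assume that $|S|\geq2$.

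\emph{Step 1: the sequence $a_n$.} Root each component of $\sT$ at its first element in a fixed enumeration of $\Gamma$ which begins with $e$. If $g$ lies in the component with root $v_0$, let
$$\xi_g=r^{d(v_0,g)}\delta_{v_0}+\sqrt{1-r^2}\sum_v r^{d(v,g)}\delta_v\in\ell^2(\Gamma),$$
where $v$ runs over the vertices other than $v_0$ on the path from $v_0$ to $g$. Summing a geometric series gives $\lla\xi_g,\xi_{g'}\rra=r^{d(g,g')}$; compare \cite{ps}. Regard $\xi_g$ as a vector in the space $\Hi$ of square integrable $\ell^2(\Gamma)$-valued functions of $\sT$. In $\Hi$ we have $\lla\xi_g,\xi_{g'}\rra=\phi(g^{-1}g')$.

Define an isometry $V\colon\mc L\to\mc L\otimes\Hi$ by $V(g^{-1}X)=g^{-1}X\otimes\xi_g$ for $X\in M_k$. A comparison of matrix coefficients shows that, for $z\in\mc M$, the operator $V^*(z\otimes1)V$ is left multiplication by the element $z_\phi\in\mc M$ with Fourier coefficients $\phi(g)\widehat z(g)$. For a unitary $y$ of $P\mc MP$, put $\Xi(y)=(y\otimes1)V(y^*)$. If $z=y^*y'$, then
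\begin{equation}\label{Xi}
\lla\Xi(y'),\Xi(y)\rra=\tau_P(y\,z_\phi\,y'^*)=\tau_P(z_\phi z^*)=\psi(z).
\end{equation}
Thus $\psi$ is positive definite. Since $\mu$ is symmetric, $a_n=\int u^n\,d\nu(u)$ for a positive measure $\nu$ on $[-1,1]$ of mass at most $1$. Let $\sigma$ be the maximum of $|u|$ on the support of $\nu$. For even $L$ we obtain
\begin{equation}\label{moments}
a_L\geq a_1^L\geq e^{-\delta L},\qquad a_{2L}\leq\sigma^{2L},\qquad a_L^{1/L}\to\sigma\quad(L\to\infty).
\end{equation}

\emph{Step 2: a vector-valued function on the forest.} For $g\in\Gamma$ put
$$f(g)=\E_\mu\big[y\,g^{-1}\,\widehat y(g)^*\big]\in\mc L.$$
The series $y^*=\sum_gg^{-1}\widehat y(g)^*$ is orthogonal, and $\|y\|\leq1$. So $\sum_gu(g)f(g)$ converges unconditionally, to a vector of norm at most $1$, whenever $|u|\leq1$. By \eqref{spread}, $\|\E_\mu[u(y)y]\|\leq\rho^{L/2}$ in $\mc L$ for every scalar function $u$ with $|u|\leq1$. Expanding $\widehat y(g)^*$ in matrix units, we get
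\begin{equation}\label{small}
\|f(g)\|\leq k^2\rho^{L/2}.
\end{equation}

For a vertex $v$ and an oriented edge $(v,v')$ of $\sT$, define
$$C(v)=\sum_gr^{d(v,g)}f(g),\qquad B(v,v')=\sum_gr^{d(v',g)}\,\mathbf 1(v,g;v,v')\,f(g),$$
and
$$I(v,v')=\lla B(v,v'),B(v',v)\rra.$$
Thus $B(v,v')$ is a sum over the side of the edge containing $v'$, and
\begin{equation}\label{split}
C(v)=B(v',v)+rB(v,v').
\end{equation}
Set $I(v,v')=0$ if $\{v,v'\}$ is not an edge, and let $\iota=\sup_{v,v'}\E|I(v,v')|$. Our aim is to bound $\iota$ from below.

Work in the component of $e$. Put $b(e)=C(e)$, and put $b(v)=B(v^-,v)$ if $v$ has parent $v^-$. Let
$$D_n=\E\sum_{d(e,v)=n}\|b(v)\|^2.$$
We have $\E\lla b(e),P\rra=\sum_g\phi(g)\tau_P(f(g))=a_L$. On the other hand, $\E_\mu\Xi(y)=\sum_gf(g)\otimes\xi_g$ has coordinate $b(e)$ at $e$, and coordinate $\sqrt{1-r^2}\,b(v)$ at each other vertex $v$ of the component. By \eqref{Xi}, the square of its norm is $a_{2L}$. Hence
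\begin{equation}\label{D}
D_0\geq a_L^2,\qquad D_n\leq\frac{a_{2L}}{1-r^2}\quad(n\geq0).
\end{equation}

\emph{Step 3: finding an edge.} We have $b(v)=f(v)+r\sum b(v')$, where $v'$ runs over the children of $v$. Take the inner product with $C(v)$. By \eqref{split},
$$\lla b(v'),C(v)\rra=I(v,v')+r\|b(v')\|^2,\qquad\lla b(v),C(v)\rra=\|b(v)\|^2+rI(v^-,v),$$
where the last term is absent if $v=e$. Therefore
$$\|b(v)\|^2\leq r^2\sum_{v'\text{ child of }v}\|b(v')\|^2+\|f(v)\|+\sum_{s\in S}|I(v,vs)|.$$
The vertices at distance $n$ from $e$ lie in $S^n$. Summing over them and using \eqref{small} gives
$$D_n\leq r^2D_{n+1}+|S|^n\big(k^2\rho^{L/2}+|S|\iota\big).$$
Iterate this up to $R=\lceil\delta L/\log|S|\rceil$. By \eqref{moments} and \eqref{D},
$$a_L^2\leq\frac{r^{2R}\sigma^{2L}}{1-r^2}+|S|e^{\delta L}\big(k^2\rho^{L/2}+|S|\iota\big).$$
The factor $r^{2R}$ decays exponentially in $L$, while $\sigma^{2L}/a_L^2$ grows subexponentially. So the first term on the right is at most $a_L^2/2$ for large $L$. Since $a_L^2\geq e^{-2\delta L}$ and $\rho^{L/2}\leq e^{-10\delta L}$, we conclude that $\iota>e^{-4\delta L}$ for large $L$.

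Choose $o$ and $s\neq e$ with $\E|I(o,os)|\geq e^{-4\delta L}$. Choose $\chi$ so that $\chi(o^{-1}\sT)I(o,os)=|I(o,os)|$. With $z=y^*y'$ we have
$$\lla f(og'),f(og)\rra=c\,\E_\mu\Tr\big(\widehat y(og)\,\widehat z(g^{-1}g')\,\widehat{y'}(og')^*\big).$$
Expanding $I(o,os)$ and using the invariance of $\sT$, we obtain
$$\E|I(o,os)|=\sum_{g,g'}\kappa(g,g')\lla f(og'),f(og)\rra=c\sum_{\alpha,\beta,\gamma}\E_\mu\,\mc B\big(z_{\beta\gamma};\,o^{-1}y_{\alpha\beta},\,o^{-1}y'_{\alpha\gamma}\big).$$
The rearrangements are justified by the absolute convergence noted before \eqref{Bbound}.
\end{proof}

Combining this lemma with Proposition \ref{maps} gives the lower estimate on which both of our theorems rest.

\begin{prop}\label{lower}
Let $2\leq p<\infty$ and $0<\varepsilon<1$. Let $L$ be a sufficiently large even integer and $m=\lfloor\rho^{-L/4}\rfloor$. Then there are distinct elements $w_1,\ldots,w_m$ in the support of $\mu^{*2L}$, normal functionals $\omega_1,\ldots,\omega_m$ on $\mc M$, and complete contractions $\Psi_n\colon M_k(C^*_{\ell^p}(\Gamma))\to M_{d_n}$ such that
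$$|\omega_j(w_j)|\geq m^{-1/p-\varepsilon}\qquad\text{and}\qquad\lim_{n\to\infty}\tr\big(\Psi_n(z)U_{j,n}^*\big)=\omega_j(\lambda(z))$$
for all $j$ and all $z\in M_k(C^*_{\ell^p}(\Gamma))$.
\end{prop}

\begin{proof}
Apply Lemma \ref{edge} with $\delta<\frac\varepsilon{20}\log(1/\rho)$. For some triple $\alpha,\beta,\gamma$, the random variable
$$Z(y,y')=\big|\mc B\big((y^*y')_{\beta\gamma};\,o^{-1}y_{\alpha\beta},\,o^{-1}y'_{\alpha\gamma}\big)\big|$$
has mean at least $e^{-4\delta L}/(ck^3)$. It is bounded by $(1-r)^{-1/2}$, by \eqref{Bbound}, and $r$ does not depend on $L$. So for large $L$ the event $Z\geq e^{-5\delta L}$ has probability at least $e^{-5\delta L}$.

We choose pairs $(y_j,y_j')$, $1\leq j\leq m$, in this event one at a time. Writing $w_j=y_j^*y_j'$, we require that
$$|\lla y_j,y_i\rra|,\quad|\lla y'_j,y'_i\rra|,\quad|\lla w_j,w_i\rra|\ \leq\ 1/m\qquad(i<j).$$
By \eqref{spread} and Markov's inequality, at each stage these conditions exclude a set of probability at most $3m^3\rho^L\leq3\rho^{L/4}$. This is less than $e^{-5\delta L}$ for large $L$, so the choice is possible. The $w_j$ are distinct, and the Gram matrices of $(y_j)$ and $(y_j')$ in $\mc L$ have norm at most $2$. Since $c\geq1/k$, the tuples
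$$x_j=(2k)^{-1/2}o^{-1}(y_j)_{\alpha\beta},\qquad x_j'=(2k)^{-1/2}o^{-1}(y'_j)_{\alpha\gamma}$$
are admissible.

Let $\Phi_n$ be the maps given by Proposition \ref{maps} for these tuples, and put
$$\Psi_n(z)=\Phi_n(z_{\beta\gamma}),\qquad\omega_j(w)=\frac{1-r}4(4m)^{-1/p}\,\mc B(w_{\beta\gamma};x_j,x_j').$$
Each $\omega_j$ is normal by \eqref{Bbound}, and the limit formula holds. Finally,
$$|\omega_j(w_j)|\geq\frac{1-r}{8k}(4m)^{-1/p}e^{-5\delta L}\geq m^{-1/p-\varepsilon}$$
for large $L$, because $5\delta<\frac\varepsilon4\log(1/\rho)$.
\end{proof}

\section{Homomorphisms between $\ell^p$-$C^*$-algebras}\label{homs}

We can now prove the main theorem. We will use that, for each $d$, the formula
\begin{equation}\label{state}
X\otimes Y\mapsto\tr(XY^{\mathrm t})
\end{equation}
defines a state on $M_d\otimes M_d$, namely the vector state of $d^{-1/2}\sum e_i\otimes e_i$. Note that $U_{j,n}^{\mathrm t}=U_{j,n}^*$.

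\begin{theorem}\label{main}
Let $\Gamma$ be an almost treeable group, $G$ a group containing $\F_2$, and $2\leq q<p\leq\infty$. Then every $*$-homomorphism
$$\theta\colon C^*_{\ell^q}(G)\to C^*_{\ell^p}(\Gamma)\otimes\mc K$$
vanishes after composition with the quotient map onto $C^*_r(\Gamma)\otimes\mc K$. In particular, there is no unital $*$-homomorphism $C^*_{\ell^q}(G)\to C^*_{\ell^p}(\Gamma)$.
\end{theorem}

\begin{proof}
Suppose that the composition is nonzero, so that it is nonzero at the identity. Restricting $\theta$ to $C^*_{\ell^q}(\F_2)$, we may assume that $G=\F_2$. Composing with a canonical quotient map, we may assume that $p<\infty$. The projection $\theta(1)$ is unitarily equivalent to one in some $M_k(C^*_{\ell^p}(\Gamma))$, so we may also assume that $\theta$ takes values in this matrix algebra. Put $P=\lambda(\theta(1))\neq0$.

By Corollary \ref{trace}, $\tau_P\circ\lambda\circ\theta$ is the canonical trace of $C^*_{\ell^q}(\F_2)$. Since $\tau_P$ is faithful, $g\mapsto\lambda(\theta(g))$ extends to an embedding of $C^*_r(\F_2)$ in $P\mc MP$. Let $\mu$ be the uniform measure on the images of the two generators and their inverses. By Fell's absorption principle and Kesten's theorem \cite{kes}, \eqref{gap} holds with $\rho=\sqrt3/2$.

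Choose $0<\varepsilon<1/q-1/p$ and apply Proposition \ref{lower}. We have $w_j=\lambda(\theta(g_j))$ for distinct words $g_j\in\F_2$ of length at most $2L$. Choose scalars $c_j$ of modulus one with $c_j\omega_j(w_j)=|\omega_j(w_j)|$. Each $\Psi_n\circ\theta$ is a complete contraction, so \eqref{state} and Lemma \ref{upper} give
\begin{align*}
m^{1-1/p-\varepsilon}&\leq\lim_{n\to\infty}\Big|\sum_{j=1}^mc_j\tr\big(\Psi_n(\theta(g_j))U_{j,n}^*\big)\Big|\\
&\leq\sup_n\Big\|\sum_{j=1}^mg_j\otimes c_jU_{j,n}\Big\|_{C^*_{\ell^q}(\F_2)\otimes M_{d_n}}\leq(2L+1)^2m^{1-1/q}.
\end{align*}
Since $m$ grows exponentially with $L$, this is false for large $L$.
\end{proof}

\begin{corollary}\label{morita}
Let $\Gamma$ and $\Gamma'$ be almost treeable groups containing $\F_2$, and let $p,q\in[2,\infty]$. If $C^*_{\ell^p}(\Gamma)$ and $C^*_{\ell^q}(\Gamma')$ are Morita equivalent, then $p=q$. In particular, for each lattice $\Gamma$ in $SL(2,\R)$ or $SL(2,\C)$, the algebras $C^*_{\ell^p}(\Gamma)$, $2\leq p\leq\infty$, are pairwise nonisomorphic.
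\end{corollary}

\begin{proof}
Suppose that $q<p$. Morita equivalent unital $C^*$-algebras are stably isomorphic. This yields a $*$-homomorphism $C^*_{\ell^q}(\Gamma')\to C^*_{\ell^p}(\Gamma)\otimes\mc K$ whose range lies in no proper closed ideal, contrary to Theorem \ref{main}. The case $p<q$ is symmetric, and the last statement follows from Example \ref{lattices}.
\end{proof}

For free groups we obtain a complete classification.

\begin{corollary}\label{free}
Let $p,q\in[2,\infty]$ and $2\leq d,d'\leq\infty$.
\begin{itemize}
\item[(i)] There is a unital $*$-homomorphism $C^*_{\ell^q}(\F_{d'})\to C^*_{\ell^p}(\F_d)$ if and only if $q\geq p$.
\item[(ii)] The algebras $C^*_{\ell^q}(\F_{d'})$ and $C^*_{\ell^p}(\F_d)$ are isomorphic if and only if they are Morita equivalent, if and only if $p=q$ and $d=d'$.
\end{itemize}
\end{corollary}

\begin{proof}
(i) If $q\geq p$, compose the canonical quotient map onto $C^*_{\ell^p}(\F_{d'})$ with the embedding induced by an inclusion $\F_{d'}\subset\F_d$. The converse is Theorem \ref{main}.

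(ii) Morita equivalence forces $p=q$ by Corollary \ref{morita}. It forces $d=d'$ because $K_1(C^*_{\ell^p}(\F_d))\cong K_1(C^*_r(\F_d))$ by \cite{bew}, and the latter is free abelian of rank $d$ by \cite{pv}.
\end{proof}

\section{Exact subalgebras of $C^*_{\ell^p}(\Gamma)$}\label{subalgebras}

Ruan and Wiersma proved that $C^*_{\ell^p}(\F_d)$ is not exact when $p>2$ \cite{rw}. Proposition \ref{lower} does not require the unitaries to come from a group, and so it yields a statement about all subalgebras. We use a criterion of Haagerup \cite[Lemma 2.2]{h85}: if a finite von Neumann algebra $N$ is not injective, then there are a nonzero central projection $P\in N$ and unitaries $u_1,\ldots,u_l$ of $PN$ with $\|\sum u_i\otimes\bar u_i\|<l$.

\begin{theorem}\label{exact}
Let $\Gamma$ be almost treeable and $2<p\leq\infty$. If $A$ is an exact $C^*$-subalgebra of $M_k(C^*_{\ell^p}(\Gamma))$, then the weak closure of $\lambda(A)$ in $M_k(VN(\Gamma))$ is injective.
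\end{theorem}

\begin{proof}
Suppose that the weak closure $N$ is not injective, and choose $P$ and $u_1,\ldots,u_l$ by Haagerup's criterion. The law $\mu$ of $u_i^*u_{i'}$, for $i$ and $i'$ independent and uniform, is symmetric and satisfies \eqref{gap} for some $\rho<1$. Choose a finite $p_0$ with $2<p_0\leq p$, and choose $0<\varepsilon<1/2-1/p_0$. Apply Proposition \ref{lower} with exponent $p_0$, and regard the $\Psi_n$ as maps on $A$ by means of the canonical quotient map. Each $w_j$ is a contraction in $N$ and each $\omega_j$ is normal. By the Kaplansky density theorem, there are contractions $z_j\in A$ with $\omega_j(\lambda(z_j))\geq\frac12m^{-1/p_0-\varepsilon}$.

Let $\mc Q=\prod_nM_{d_n}$, fix a free ultrafilter $\mc U$, and let $\mc I$ be the ideal of sequences $(X_n)$ with $\lim_{\mc U}\tr(X_n^*X_n)=0$. By \eqref{state}, the formula
$$\Omega\big(z\otimes(X_n)\big)=\lim_{\mc U}\tr\big(\Psi_n(z)X_n^{\mathrm t}\big)$$
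defines a functional of norm at most $1$ on $A\otimes\mc Q$. It vanishes on $A\otimes\mc I$ by the Cauchy-Schwarz inequality. As $A$ is exact, $\Omega$ descends to a functional of norm at most $1$ on $A\otimes(\mc Q/\mc I)$.

The limit trace is faithful on $\mc Q/\mc I$. So the images $\widetilde U_j$ of the sequences $(U_{j,n})_n$ are the canonical generators of a copy of $C^*_r(\F_m)$. By \cite[Proposition 1.1]{hp}, $\|\sum z_j\otimes\widetilde U_j\|\leq2\sqrt m$ for any contractions $z_j$. Hence
$$\tfrac12m^{1-1/p_0-\varepsilon}\leq\sum_{j=1}^m\omega_j(\lambda(z_j))=\Omega\Big(\sum_{j=1}^mz_j\otimes\widetilde U_j\Big)\leq2\sqrt m,$$
which is false for large $m$.
\end{proof}

We close with a limitation of these results.

\begin{example}
The matrix algebras in Theorems \ref{main} and \ref{exact} cannot be replaced by arbitrary coefficient algebras. By Fell's absorption principle, $g\mapsto g\otimes g$ extends to a unital embedding of the exact algebra $C^*_r(\F_2)=C^*_{\ell^2}(\F_2)$ in $C^*_{\ell^p}(\F_2)\otimes C^*_r(\F_2)$, for every $p$. Our construction also depends on the existence of forests, and we do not know whether the algebras $C^*_{\ell^p}(\Gamma)$ are pairwise nonisomorphic for $\Gamma=\F_2\times\F_2$ or $\Gamma=SL(3,\Z)$.
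\end{example}

\begin{thebibliography}{99}

\bibitem{ag} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem{bow} L. Bowen, \emph{Cheeger constants and $L^2$-Betti numbers}, Duke Math. J. \textbf{164} (2015), 569--615.

\bibitem{boz} M. Bo\.zejko, \emph{Positive-definite kernels, length functions on groups and a noncommutative von Neumann inequality}, Studia Math. \textbf{95} (1989), 107--118.

\bibitem{bg} N. P. Brown and E. P. Guentner, \emph{New $C^*$-completions of discrete groups and related spaces}, Bull. Lond. Math. Soc. \textbf{45} (2013), 1181--1193.

\bibitem{bew} A. Buss, S. Echterhoff and R. Willett, \emph{Exotic crossed products and the Baum--Connes conjecture}, J. Reine Angew. Math. \textbf{740} (2018), 111--159.

\bibitem{h79} U. Haagerup, \emph{An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. \textbf{50} (1979), 279--293.

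\bibitem{h85} U. Haagerup, \emph{Injectivity and decomposition of completely bounded maps}, Lecture Notes in Math. \textbf{1132}, Springer, 1985, 170--222.

\bibitem{hp} U. Haagerup and G. Pisier, \emph{Bounded linear operators between $C^*$-algebras}, Duke Math. J. \textbf{71} (1993), 889--925.

\bibitem{kes} H. Kesten, \emph{Symmetric random walks on groups}, Trans. Amer. Math. Soc. \textbf{92} (1959), 336--354.

\bibitem{dls} T. de Laat and T. Siebenand, \emph{Exotic group $C^*$-algebras of simple Lie groups with real rank one}, Ann. Inst. Fourier \textbf{71} (2021); arXiv:1912.02128.

\bibitem{o} R. Okayasu, \emph{Free group $C^*$-algebras associated with $\ell_p$}, Internat. J. Math. \textbf{25} (2014), 1450065.

\bibitem{prs} V. I. Paulsen, M. Rahaman and E. Samei, \emph{Amenable traces and the joint numerical radius}, arXiv:2606.18369.

\bibitem{pv} M. Pimsner and D. Voiculescu, \emph{$K$-groups of reduced crossed products by free groups}, J. Operator Theory \textbf{8} (1982), 131--156.

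\bibitem{po} S. Popa, \emph{On Ozawa's property for free group factors}, Int. Math. Res. Not. (2007), rnm036.

\bibitem{ps} T. Pytlik and R. Szwarc, \emph{An analytic family of uniformly bounded representations of free groups}, Acta Math. \textbf{157} (1986), 287--309.

\bibitem{rw} Z.-J. Ruan and M. Wiersma, \emph{On exotic group $C^*$-algebras}, J. Funct. Anal. \textbf{271} (2016), 437--453.

\bibitem{sw} E. Samei and M. Wiersma, \emph{Exotic $C^*$-algebras of geometric groups}, J. Funct. Anal. \textbf{286} (2024); arXiv:1809.07007.

\bibitem{walt} M. E. Walter, \emph{$W^*$-algebras and nonabelian harmonic analysis}, J. Funct. Anal. \textbf{11} (1972), 17--38.

\bibitem{was} S. Wassermann, \emph{On tensor products of certain group $C^*$-algebras}, J. Funct. Anal. \textbf{23} (1976), 239--254.

\bibitem{wf} M. Wiersma, \emph{$L^p$-Fourier and Fourier-Stieltjes algebras for locally compact groups}, J. Funct. Anal. \textbf{269} (2015), 3928--3951.

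\bibitem{w} M. Wiersma, \emph{Constructions of exotic group $C^*$-algebras}, Illinois J. Math. \textbf{60} (2016), 655--667.

\bibitem{wise} D. T. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. \textbf{209}, Princeton University Press, 2021.

\end{thebibliography}

\end{document}
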